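\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lat}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}

\title{The Chromatic Number of Grassmann Graphs\\ in Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the chromatic number of the Grassmann graph $J_q(n,m)$ for every prime power $q$, every $m\ge2$ and every sufficiently large $n$. Let $\omega=\binom{n-m+1}{1}_q$ be its clique number. Then $\chi(J_q(n,m))$ equals $\omega$ if $n-m+1$ has no prime factor at most $m$, equals $\omega+q+1$ if $n-m+1$ is even, and equals $\omega+1$ otherwise. In particular, large sets of $q$-Steiner systems $S_q(m-1,m,n)$ exist for all large admissible $n$. We also decide, for large $n$, which Grassmann graphs are cores.
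\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$. We write $\G_j$ for the set of $j$-dimensional subspaces of $\F_q^n$, so that $|\G_j|=\binom nj_q$, and we abbreviate $\binom j1_q=(q^j-1)/(q-1)$ to $[j]$. The Grassmann graph $J_q(n,m)$ has vertex set $\G_m$, with an edge between any two $m$-spaces that share an $(m-1)$-space. A proper coloring of it is a partition of $\G_m$ into constant dimension codes of subspace distance at least $4$. The $m$-spaces through an $(m-1)$-space form a clique of size
$$\omega=[n-m+1],$$
and this is the clique number when $n\ge2m$. A coloring with $\omega$ colors is the same as a partition of $\G_m$ into $q$-Steiner systems $S_q(m-1,m,n)$, that is, into families covering each $(m-1)$-space exactly once. Such a partition is called a \emph{large set}.

For the Johnson graph, the analogue for sets, one has $n-m+1\le\chi(J(n,m))\le n$ \cite{GS}. Keevash \cite{K2} proved that large sets of Steiner systems exist, so the lower bound is attained for large $n$ under the natural divisibility conditions. D'haeseleer and Taranchuk \cite{DT} took up the problem for Grassmann graphs and proved that
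$$[n-m+1]\le\chi(J_q(n,m))\le[n].$$
These bounds differ by a factor of about $q^{m-1}$. The following is also known.

\begin{enumerate}
\item For $m=2$, a large set is a line parallelism of $\PG(n-1,q)$. Parallelisms exist when $n$ is a power of two \cite{B74}, and for all even $n$ when $q=2$ \cite{Baker} or $q\in\{3,4,8,16\}$ \cite{XF}.
\item Meszka \cite{Meszka} proved that $\chi(J_2(n,2))=[n-1]+3$ for odd $n\ge5$.
\item Further upper bounds for Grassmann graphs and their powers come from rank metric codes \cite{DPST} and from sum-free functions \cite{HKT}.
\item For fixed $q$ and $m$, the theorem of Pippenger and Spencer \cite{PS} gives $\chi(J_q(n,m))=(1+o(1))\omega$.
\item Keevash, Sah and Sawhney \cite{KSS} proved that $q$-Steiner systems exist for all large admissible $n$. This provides a single class of a potential $\omega$-coloring.
\end{enumerate}

To our knowledge, no value of $\chi(J_q(n,m))$ with $3\le m\le n-3$ has been published; see \cite[Section 2.3]{HKT} for the binary case. We determine all the values in which $n$ is large compared with $q$ and $m$.

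\begin{thm}\label{Main}
For every prime power $q$ and every $m\ge2$ there is an $n_0$ such that, for all $n\ge n_0$,
$$
\chi(J_q(n,m))=\binom{n-m+1}{1}_q+
\begin{cases}
0&\text{if }\gcd(n-m+1,\,m!)=1,\\
q+1&\text{if $n-m+1$ is even},\\
1&\text{otherwise}.
\end{cases}
$$
\end{thm}

For example, for large $n$ the graph $J_q(n,3)$ needs $[n-2]$ colors if $n\equiv1,3\pmod6$, one more if $n\equiv5\pmod 6$, and $q+1$ more if $n$ is even. The first case of the theorem is the existence of large sets of $S_q(m-1,m,n)$. The case $m=2$ gives the chromatic index of $\PG(n-1,q)$ over every finite field in all large dimensions.

A graph is a \emph{core} if each of its endomorphisms is an automorphism. Godsil and Royle \cite{GR} proved that a distance-transitive graph is either a core or has a complete core, and Huang, Lv and Wang \cite{HLW} studied which alternative holds for Grassmann graphs. A graph has a complete core exactly when its chromatic and clique numbers agree, so we obtain the following.

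\begin{cor}
For $m\ge2$ and $n\ge n_0(q,m)$, the graph $J_q(n,m)$ is a core if and only if $n-m+1$ has a prime factor at most $m$.
\end{cor}

The lower bounds are proved in Section \ref{sec:lower}. For the upper bounds, call the set of $(m-1)$-spaces not covered by a color class the \emph{leave} of that color. In Sections \ref{sec:setup}--\ref{sec:complete} we show that any sparse choice of leaves is realized by a coloring, provided that it is realized over the integers. In Section \ref{sec:leaves} we construct leaves that match the lower bounds.

Sections \ref{sec:setup}--\ref{sec:complete} follow the absorption scheme used for ordinary designs by Delcourt and Postle \cite{DP} and by Keevash \cite{Kshort}, including its exchanges and local decoders, and the regularity boosting of Glock, K\"uhn, Lo and Osthus \cite{GKLO}. The idea of combining several approximate generating sets of a lattice is from \cite{KSS}. Our version of it, Proposition \ref{Gen}, uses random sampling and a consistency argument in the spirit of \cite{BLR}. We do not use any existence theorem for designs.

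\section{Lower bounds for $\chi(J_q(n,m))$}\label{sec:lower}

Throughout, put $a=n-m+1$ and $t=m-1$, so that $\omega=[a]$. We often use that $\gcd([i],[j])=[\gcd(i,j)]$. Both arguments in this section are standard; for the second, see \cite{B75,XF}.

\begin{prop}\label{Low1}
If $a$ has a prime factor $\ell\le m$, then $\chi(J_q(n,m))\ge\omega+1$.
\end{prop}
\begin{proof}
In a coloring with $\omega$ colors, each class covers every $t$-space once. Counting the $t$-spaces through a fixed $(m-\ell)$-space shows that $[\ell]$ divides $\binom{a+\ell-1}{\ell-1}_q$, and hence divides $[a+1]\cdots[a+\ell-1]$. But each of these factors is coprime to $[\ell]$.
\end{proof}

\begin{prop}\label{Low2}
If $a$ is even, then $\chi(J_q(n,m))\ge\omega+q+1$.
\end{prop}
\begin{proof}
The $m$-spaces through an $(m-2)$-space induce $J_q(a+1,2)$, whose color classes are partial line spreads of $\PG(a,q)$. Suppose that a partial spread misses $h$ points. Then $h\equiv[a+1]\equiv1\pmod{q+1}$, say $h=1+i(q+1)$. Outside a hyperplane there are $q^a$ points, and each line contains $0$ or $q$ of them. So the number of missed points in each hyperplane is congruent to $i+1$ modulo $q$. If $i\le q-2$, this number is at least $i+1$, whereas its average is less than $h/q<i+1$. Therefore $h\ge q^2$.

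In a coloring with $\omega+d$ colors, each of the $q\omega+1$ points is missed by exactly $d$ colors. Thus $d(q\omega+1)\ge q^2(\omega+d)$, which forces $d\ge q+1$.
\end{proof}

\section{Colorings as perfect matchings}\label{sec:setup}

From now on $q$ and $m$ are fixed, $n$ is large, $N=q^n$ and $r=[m]+1$. We write $\tO(x)$ for $O(n^{O(1)}x)$. An event holds \emph{with high probability} if it fails with probability $O(N^{-K})$ for every fixed $K$, so that union bounds over $N^{O(1)}$ such events are harmless. The letter $\theta$ always denotes a number with
$$N^{-1/(2r)}\le\theta\le N^{-\eta}$$
for some fixed $\eta>0$. This condition survives multiplication by a fixed power of $n$. Sets are identified with their characteristic vectors, and $\one$ is the all-one vector.

\subsection{The hypergraphs and their lattices}

Let $C$ be a set of $k$ colors, where $\omega\le k\le\omega+q$. A \emph{flat} is a pair $(X,D)$ with $X\le\F_q^n$ and $D\subseteq C$. Its \emph{rank} is $\dim X+|D|$. Flats form a modular lattice under componentwise inclusion, and $\mathbb G=\GL_n(q)\times\Sym(C)$ acts on it. We write $X$ for $(X,\emptyset)$ and $(X,c)$ for $(X,\{c\})$.

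For $j\in\{t,m\}$ define a hypergraph $H_j$ as follows. Its vertices are the flats of rank $j$ with at most one color. Its edges are the flats $(U,c)$ with $U\in\G_j$, and we identify an edge with the set of vertices that it contains:
$$e(U,c)=\{U\}\cup\{(T,c):T\in\G_{j-1},\ T\le U\}.$$
All degrees are $\Theta(N)$, and $\mathbb G$ is transitive on edges. Two distinct vertices of an edge meet in a flat of rank $j-1$, and their join is that edge. In particular, two edges share at most one vertex. A matching in $H=H_m$ is a partial proper coloring of $J_q(n,m)$. We call a vertex set \emph{matchable} if it is a disjoint union of edges.

A vector $x$ on $V(H_j)$ is \emph{$\theta$-bounded} if $\sum_{v\ge F}|x(v)|\le\theta N$ for every flat $F$ of rank $j-1$. This applies in particular to vectors on $\G_j$. It implies
\begin{equation}\label{bdd}
\sum_{v\ge F}|x(v)|=O(\theta N^{j-i})\qquad\text{for every flat $F$ of rank $i<j$.}
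\end{equation}
Also, only $O(\theta N)$ edges through a given vertex contain another vertex from a given $\theta$-bounded set.

Let $\partial:\Z^{\G_j}\to\Z^{\G_{j-1}}$ send a subspace to the sum of its hyperplanes. Put $\Lambda=\partial\Z^{\G_m}$, and let $\Lat$ be the lattice generated by the edges of $H$. For $T\in\G_t$, the functional
$$\beta_T(x)=\sum_{c}x(T,c)-\sum_{U>T}x(U)$$
vanishes on $\Lat$.

\begin{lem}\label{Lattice}
Write a vector on $V(H)$ as $x=(x_0,(x_c)_{c\in C})$ with $x_0\in\Z^{\G_m}$ and $x_c\in\Z^{\G_t}$. If every $x_c$ lies in $\Lambda$ and $\sum_cx_c=\partial x_0$, then $x\in\Lat$.
\end{lem}
\begin{proof}
Choose $y_c$ with $\partial y_c=x_c$, and add $x_0-\sum_cy_c\in\ker\partial$ to one of them. Then $x=\sum y_c(U)e(U,c)$.
\end{proof}

In a space $W$ of dimension $2m-1$, the inclusion matrix of $t$-spaces and $m$-spaces is square and nonsingular \cite{Kantor}. Let $\Delta$ be the absolute value of its determinant. For each $t$-space $T\le W$ there are integers $\alpha_U=O(1)$ with $\Delta T=\sum_{U\le W}\alpha_U\partial U$. Hence $\Delta\Z^{\G_t}\subseteq\Lambda$, and
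\begin{equation}\label{decode}
\Delta\big((T,c)-(T,c')\big)=\sum_{U\le W}\alpha_U\big(e(U,c)-e(U,c')\big).
\end{equation}
We call the edges on the right a \emph{decoder} for $(T,c,c')$.

\subsection{Three probabilistic tools}

A \emph{task} in $H_j$ consists of a flat $B$ of bounded rank, called the base, a nonempty set of vertices contained in $B$, called the roots, and a set $Z$ of boundedly many vertices. We require that no $z\in Z$ is contained in $B$, and that each meet $z\wedge B$ is contained in a root. A \emph{copy} of $Z$ is a set $gZ$, where $g\in\mathbb G$ fixes $B$ pointwise.

\begin{lem}\label{Embed}
Consider a list of tasks whose roots, counted with multiplicity, form a $\theta$-bounded vector. Give each task a $\theta$-bounded forbidden set. Then one can choose a copy for each task, avoiding its forbidden set, so that the copies are pairwise disjoint and their union is $O(\theta)$-bounded.
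\end{lem}
\begin{proof}
Let $g$ be uniform in the pointwise stabilizer of $B$, let $z\in Z$, and let $F=z\wedge B$ have rank $i<j$. Then $gz$ is uniform on a set of $\Theta(N^{j-i})$ vertices containing $F$. By \eqref{bdd},
\begin{equation}\label{avoid}
\text{a random copy meets a given $\theta$-bounded set with probability $O(\theta)$.}
\end{equation}
Let $Y$ be a flat of rank $j-1$, and let $i'$ be the rank of $Y\wedge F$. If $Y\le gz$, then either $i'=i$, or $i'=i-1$ and $gz=Y\vee F$. Only $O(N)$ vertices contain $Y$, so in both cases $\Pr(Y\le gz)=O(N^{i'+1-j})$. The flat $Y$ has $O(1)$ subflats, and one of rank $i'$ lies in a root of $O(\theta N^{j-i'})$ tasks. So the sum of $\Pr(Y\le gz)$ over all tasks and all $z$ is at most $K\theta N$, for some constant $K$.

Treat the tasks in order. Choose each copy uniformly among those that avoid the forbidden set and all earlier copies, and stop if the union ceases to be $5K\theta$-bounded. By \eqref{avoid}, at least half of the copies are available at every step. The increments in the number of used vertices containing $Y$ are bounded, and their conditional expectations sum to at most $2K\theta N$. By the Chernoff bound for such sums, this number exceeds $5K\theta N$ with probability $e^{-\Omega(\theta N)}$. So with high probability the process succeeds.
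\end{proof}

\begin{lem}\label{Sample}
Let $A_1,\dots,A_{h+1}$ be independent, identically distributed random subgroups of an abelian group $A$. Then
$$\Pr(A_{h+1}\not\subseteq A_1+\dots+A_h)\le\frac{\ell}{h+1},$$
where $\ell=\log_2|A|$ if $A$ is finite, and $\ell=O(d)$ if $A=\Z^d$ and the $A_i$ are generated by vectors of bounded norm.
\end{lem}
\begin{proof}
The probability that $A_i\not\subseteq A_1+\dots+A_{i-1}$ is nonincreasing in $i$. It therefore suffices to show that this event occurs for at most $\ell$ indices, which is clear if $A$ is finite. In $\Z^d$, add the generators one at a time. At most $d$ steps raise the rank, and each of them multiplies the covolume by $O(1)$. Every other step that enlarges the lattice divides the covolume by at least $2$. The covolume of an integer lattice in its span is at least $1$, so there are $O(d)$ enlargements.
\end{proof}

We use the following theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ}. Let $0<\delta<1$, $s\ge2$, $\varepsilon=\delta/(50s^2)$, and let $D$ be large. Suppose that an $s$-uniform hypergraph has degrees at most $D$, codegrees at most $D^{1-\delta}$, and at most $\exp(D^{\varepsilon^2})$ edges. Suppose that we are given at most $\exp(D^{\varepsilon^2})$ nonnegative weight functions $w$ on its edge set $E$, each with $w(E)\ge D^{1+\delta}\max_e w(e)$. Then some matching $M$ satisfies $w(M)=(1\pm D^{-\varepsilon})w(E)/D$ for all of them.

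\begin{lem}\label{Nibble}
Let $s\ge2$ and $K$ be fixed. Consider an $s$-uniform hypergraph on a subset of $V(H_j)$ with all degrees $(1+O(N^{-1/3}))D$ and all codegrees $O(D/N)$, where $\Omega(N)\le D\le N^K$. It has a matching whose set of uncovered vertices is $N^{-\rho}$-bounded, where $\rho=\rho(s,K)\in(0,1)$.
\end{lem}
\begin{proof}
We may take $D$ to be the maximum degree. Put $\delta=1/(4K)$. For each flat $F$ of rank $j-1$ lying in at least $N^{1/2}$ vertices of the hypergraph, let $w_F(e)$ be the number of vertices of $e$ containing $F$. The theorem applies to these functions, and the resulting matching misses $O(N^{1-\varepsilon}+N^{2/3})$ vertices containing any flat of rank $j-1$.
\end{proof}

\section{Constructing an absorber}\label{sec:absorber}

\subsection{Sparse generating sets}

Call a set $\Q$ of edges \emph{$\theta$-sparse} if each vertex lies in $\tO(1)$ of its members and the set $V(\Q)$ of covered vertices is $\tO(\theta)$-bounded. Let $\langle\Q\rangle$ be the lattice generated by $\Q$.

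\begin{prop}\label{Gen}
Let $R\subseteq V(H_j)$ be $\theta$-bounded. There are a $\theta$-sparse set $\Q$ and an endomorphism $\pi$ of $\Z^{V(H_j)}$ such that $\pi(v)=v$ for all $v\in R$, and $\pi(e)\in\langle\Q\rangle$ for every edge $e$ of $H_j$.
\end{prop}
\begin{proof}
Let $s=[j]+1$ be the size of an edge, and let $I=\{1,\dots,5n\}$. Make the following choices independently for each $i\in I$. Put each vertex into a set $K_i$ independently with probability $\theta$. Then, independently for each vertex $v$, choose a uniformly random edge $f_i(v)$ through $v$ whose other vertices lie in $K_i$. Define a homomorphism $\pi_i$ into $\Z^{K_i}$ by
$$\pi_i(v)=v-f_i(v),$$
with $\pi_i(v)=0$ if no such edge exists. The edges through $v$ are otherwise disjoint, and $\theta^{s-1}N\ge N^{1/2}$. So with high probability there are always $\Theta(\theta^{s-1}N)$ choices for $f_i(v)$.

For each pair $\{i,i'\}\subseteq I$, independently sample a list $\mathcal S_{ii'}$ of $\lceil n^3\theta N^j\rceil$ uniformly random edges. Let $R'$ be the union of $R$ and all sampled edges. Let $\Q$ consist of the sampled edges and all $f_i(v)$ with $v\in R'$ and $i\in I$.

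\medskip\noindent\textbf{Claim 1}: With high probability $\Q$ is $\theta$-sparse.

By the Chernoff bound, each vertex lies in $\tO(1)$ sampled edges, and $R'$ and all the $K_i$ are $\tO(\theta)$-bounded. These sets cover $V(\Q)$. Fix the samples, an index $i$ and a vertex $w$. There are $\tO(\theta N)$ pairs $(v,e)$ with $v\in R'\setminus\{w\}$ and $v,w\in e$. Each satisfies $e\setminus\{v,w\}\subseteq K_i$ with probability $\theta^{s-2}$, independently for distinct $e$. So with high probability $\tO(\theta^{s-1}N)$ of them do. Given $K_i$, each of these has $f_i(v)=e$ with probability $O(1/(\theta^{s-1}N))$. Another Chernoff bound shows that $w$ lies in $\tO(1)$ edges $f_i(v)$ with $v\in R'$, which proves the claim.

\medskip
Let $A_{ii'}(e)$ be the subgroup of $\Z^{K_i\cup K_{i'}}$ generated by
$$\pi_i(e),\qquad\pi_{i'}(e),\qquad\pi_i(v)-\pi_{i'}(v)\quad(v\in e).$$
If $e$ is sampled and all $f_i(v)$ exist, then $A_{ii'}(e)\subseteq\langle\Q\rangle$. Call $\{i,i'\}$ \emph{bad for $e$} if $A_{ii'}(e)\not\subseteq\sum_{e'\in\mathcal S_{ii'}}A_{ii'}(e')$.

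\medskip\noindent\textbf{Claim 2}: With high probability, every edge $e$ has a set $I_e\subseteq I$ of more than $3n$ indices containing no pair that is bad for $e$.

Apply Lemma \ref{Sample} conditionally on the sets $K_i,K_{i'}$ and the maps $\pi_i,\pi_{i'}$, and use $\mathbb E|K_i\cup K_{i'}|=O(\theta N^j)$. This shows that a given pair is bad for a uniformly random edge with probability $O(n^{-3})$. The random choices have a $\mathbb G$-invariant distribution, and badness does not depend on $R$. So the same bound holds for each fixed edge $e$. For disjoint pairs these events are independent. The probability that there are $n$ disjoint bad pairs for $e$ is thus at most $(25n^2\cdot O(n^{-3}))^n$, which is smaller than any fixed power of $1/N$. Removing a maximal family of disjoint bad pairs from $I$ proves the claim.

\medskip
Fix an outcome with all these properties, and work modulo $\langle\Q\rangle$. For $v\in e$ and $i,i'\in I_e$ we have $\pi_i(v)\equiv\pi_{i'}(v)$ and $\pi_i(e)\equiv0$. Any two of the sets $I_e$ intersect. Hence the class of $\pi_i(v)$ is the same for all edges $e\ni v$ and all $i\in I_e$. Let $\pi(v)$ be a representative of this class. For $v\in R$ we may take $\pi(v)=v$, because $f_i(v)\in\Q$. For every edge $e$ and $i\in I_e$ we now have $\pi(e)\equiv\pi_i(e)\equiv0$.
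\end{proof}

In the rest of this section we work in $H=H_m$.

\begin{lem}\label{Coeff}
Let $R\subseteq V(H)$ be $\theta$-bounded. There is a $\theta$-sparse set $\Q$ such that every subset $X\subseteq R$ with $X\in\Lat$ can be written as $\sum_{e\in\Q}\lambda_ee$ with integers $\lambda_e=\tO(1)$.
\end{lem}
\begin{proof}
Take $\Q_0$ and $\pi$ from Proposition \ref{Gen}. For each $T\in\G_t$, put a graph on the set $\{c:(T,c)\in V(\Q_0)\}$, consisting of a largest possible hypercube and a matching that attaches the remaining colors to it. Its degrees are $O(n)$. Any set of at most half the vertices of a hypercube has at least as many outgoing edges as elements. By the max-flow min-cut theorem, every integer vector on this graph with sum zero and entries $\tO(1)$ is therefore a combination of the differences along its edges, with integer coefficients $\tO(1)$.

For every edge $cc'$ of this graph, choose a decoder for $(T,c,c')$. This is a task with base $(T,\{c,c'\})$ and roots $(T,c),(T,c')$, where $Z$ is the set of the other vertices of the decoder. By Lemma \ref{Embed} we can choose the decoders so that, together with $\Q_0$, they form a $\theta$-sparse set $\Q$.

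Let $X$ be as in the statement. Then $X=\pi(X)=\sum_{e\in\Q_0}\lambda_ee$ for some integers $\lambda_e$. For each $U\in\G_m$, the coefficients of the edges through $U$ sum to $0$ or $1$. Reduce all but one of them modulo $\Delta$, and adjust the last one so as to preserve the sum. This gives $\lambda'_e\equiv\lambda_e\pmod\Delta$ with $\lambda'_e=\tO(1)$. Then $X-\sum\lambda'_ee=\Delta y$, where $y\in\langle\Q_0\rangle$ has entries $\tO(1)$ and vanishes on $\G_m$. As $\beta_T(y)=0$, the vector $y(T,\cdot)$ has sum zero for each $T$. By the first paragraph and \eqref{decode}, $\Delta y$ is a combination of decoder edges with coefficients $\tO(1)$.
\end{proof}

\subsection{From integer combinations to matchings}

We need one algebraic fact, which is the basic property of Gabidulin codes of distance $2$ \cite{Gab}. Let $L=\F_{q^s}$ with $s\ge j$, and let $\xi_1,\dots,\xi_j\in L$ be linearly independent over $\F_q$. For a linear map $\varphi:\F_q^j\to L$, put $\sigma(\varphi)=\sum_i\xi_i\varphi(e_i)$, where the $e_i$ form the standard basis.
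\begin{quote}
$(*)$ For every linear map $\psi$ from a hyperplane of $\F_q^j$ to $L$, the map $\sigma$ is a bijection from the set of extensions of $\psi$ onto $L$.
\end{quote}
Indeed, if the hyperplane is the kernel of $\nu$, the extensions are the maps $\varphi_0+x\nu$ with $x\in L$, and $\sigma(\varphi_0+x\nu)=\sigma(\varphi_0)+x\sum_i\xi_i\nu(e_i)$. The last sum is nonzero.

Take $j=s=m$, embed $\F_q^m\oplus L$ in $\F_q^n$, and identify the elements of $L$ with $q^m$ of the colors. Let $U_\varphi$ be the graph of $\varphi$. By $(*)$, the families
$$\{e(U_\varphi,\sigma(\varphi))\}_\varphi\qquad\text{and}\qquad\{e(U_\varphi,\sigma(\varphi)+1)\}_\varphi$$
are matchings with the same vertex set and no common edge. We call any image of this pair under $\mathbb G$ a \emph{trade}. There are two orbits of ordered pairs of distinct intersecting edges, according to whether the common vertex has a color, and both occur in a trade. So any two distinct intersecting edges lie in opposite matchings of some trade.

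A \emph{token at $v$} is a set $f-v$, where $f$ is an edge through $v$.

\begin{lem}\label{Link}
Let $f\ne f'$ be edges through $v$. There is a task with base $f\vee f'$, whose roots are the vertices of $f$ and $f'$, such that $Z\cup(f-v)$ and $Z\cup(f'-v)$ are both matchable.
\end{lem}
\begin{proof}
Put $B=f\vee f'$, and choose an edge $h$ with $h\wedge B=v$. Take a trade with $f$ and $h$ in opposite matchings, and another with $h$ and $f'$ in opposite matchings. Let $\Omega_1,\Omega_2$ be their vertex sets and $S_1,S_2$ the flats that they span. Moving the trades while fixing $f\vee h$ and $f'\vee h$ respectively, we may assume that
$$S_1\wedge(B\vee h)=f\vee h,\qquad S_2\wedge(S_1\vee f')=f'\vee h.$$
Modularity gives $S_1\wedge B=f$, $S_2\wedge B=f'$ and $S_1\wedge S_2=h$. Let $Z$ be the disjoint union of
$$Z_1=\Omega_1\setminus(f\cup h),\qquad h-v,\qquad Z_2=\Omega_2\setminus(f'\cup h).$$
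Each $z\in Z$ meets $B$ in a flat of rank less than $m$ inside $f$ or $f'$, and such a flat lies in a root. Finally, $Z\cup(f-v)$ is the disjoint union of the matchable sets $\Omega_1\setminus h$ and $\Omega_2\setminus f'$. The same holds with $f$ and $f'$ interchanged.
\end{proof}

We call a copy of this set $Z$ a \emph{link} between the two tokens. The next lemma lets us use small members of $\Lat$ as if they were edges.

\begin{lem}\label{Virtual}
Let $X_1,X_2,\dots$ be vertex sets, each written as a sum of boundedly many terms $\pm e$ with $e$ an edge. Suppose that the sum of all these edges, taken without signs, is $\theta$-bounded, and let $F$ be a $\theta$-bounded set. Then there are pairwise disjoint sets $Y_i$, avoiding $F$ and all the sets $X_{i'}$, such that $\bigcup Y_i$ is $O(\theta)$-bounded and both $Y_i$ and $Y_i\cup X_i$ are matchable.
\end{lem}
\begin{proof}
For each term $\pm e$ choose a trade with $e$ in its first matching. Write its vertex set as the disjoint union $e\cup Z_e$. By Lemma \ref{Embed}, with base $e$, we can make the sets $Z_e$ disjoint from each other, from $F$, and from all edges in the sums. For $v\in e$, let $f_{e,v}$ be the edge through $v$ in the second matching. The tokens $f_{e,v}-v$ are disjoint subsets of $Z_e$. The first matching shows that $Z_e$ is matchable. The second shows that $Z_e$ with all these tokens removed is matchable; in this case we say that the term \emph{releases} its tokens.

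For each $i$ and $v$, pair every negative term of $X_i$ containing $v$ with a different positive term containing $v$. One positive term is left over if $v\in X_i$, and none otherwise. By Lemmas \ref{Embed} and \ref{Link}, we can choose a link between the two tokens at $v$ of each pair, disjoint from each other and from all previous sets. Let $Y_i$ be the union of the sets $Z_e$ and the links that belong to $X_i$.

To match $Y_i$, let exactly the negative terms release their tokens, and match each token with its link. To match $Y_i\cup X_i$, let exactly the positive terms release their tokens. Every link again receives one token, and the token left over at $v\in X_i$ forms an edge with $v$.
\end{proof}

\begin{prop}\label{Absorber}
Let $R,J\subseteq V(H)$ be $\theta$-bounded. There is an $\tO(\theta)$-bounded set $A$, disjoint from $R\cup J$, such that $A\cup X$ is matchable for every $X\subseteq R$ with $X\in\Lat$.
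\end{prop}
\begin{proof}
Take $\Q$ from Lemma \ref{Coeff}, and let the positive integer $\lambda=\tO(1)$ bound the absolute values of the coefficients there. Let $d(v)$ be the degree of $v$ in $\Q$. Take $2\lambda$ formal copies of each $e\in\Q$, and for each copy and each $v\in e$ choose a token $g_v-v$ at $v$.

For each $v$ also choose $\lambda d(v)$ \emph{clones} of $v$. To form a clone, choose an edge $h$ through $v$, and then a token $h_w-w$ at each $w\in h-v$. The clone is the union of these tokens, and as a vector it equals $v-h+\sum_wh_w$. Three applications of Lemma \ref{Embed}, with single vertices as bases, make all the sets $g_v-v$, $h-v$ and $h_w-w$ disjoint from each other and from $R\cup J\cup V(\Q)$, with $\tO(\theta)$-bounded union.

Let the sets $X_i$ be all sets of the following two kinds:
\begin{enumerate}
\item the union of the tokens of one copy of $e$, which equals $\sum_{v\in e}g_v-e$;
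\item the union of a token $g_v-v$ and a clone of $v$, which equals $g_v-h+\sum_wh_w$.
\end{enumerate}
Every vertex occurs in $\tO(1)$ terms of these sums, and the terms lie in an $\tO(\theta)$-bounded set. Lemma \ref{Virtual} gives sets $Y_i$ avoiding $R\cup J$. Let $A$ be the union of the tokens $g_v-v$, the clones and the $Y_i$.

Let $X=\sum\lambda_ee$ as in Lemma \ref{Coeff}. Declare $\lambda+\lambda_e$ copies of each $e$ to be open. Cover the tokens of the other copies by sets of the first kind. At $v$, the number of tokens of open copies is $\lambda d(v)+X(v)$. Pair $\lambda d(v)$ of them with the clones of $v$, using sets of the second kind. If $v\in X$, the last token forms an edge with $v$. Now match $Y_i\cup X_i$ for each set $X_i$ that was used, and match $Y_i$ for each of the others. This gives a perfect matching of $A\cup X$.
\end{proof}

\section{Coloring with prescribed leaves}\label{sec:complete}

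We first show that deleting a bounded set leaves an almost regular subhypergraph.

\begin{lem}\label{Boost}
Let $V'\subseteq V(H)$ have $\theta$-bounded complement, and suppose that $|\beta_T(V')|\le N^{2/3}$ for all $T\in\G_t$. Then $H[V']$ has a spanning subhypergraph with all degrees $\omega/2+O(N^{2/3})$.
\end{lem}
\begin{proof}
All degrees in $H[V']$ are $\omega+O(\theta N)$. Give each of its edges $e(U,c)$ the weight $\omega/\deg_{H[V']}(U)=1+O(\theta)$. The weighted degree of $U$ is then $\omega$. That of $(T,c)$ is $\omega-\delta(T,c)$, where $\delta(T,c)=O(\theta N)$.

Let $C_T=\{c:(T,c)\in V'\}$, so that $|C_T|=\Theta(N)$. As $\beta_T$ vanishes on edges, $\sum_{c\in C_T}\delta(T,c)=\omega\beta_T(V')$. So the mean $\bar\delta_T$ of these numbers is $O(N^{2/3})$. We have
$$
\sum_{c\in C_T}\big(\delta(T,c)-\bar\delta_T\big)(T,c)=\sum_{\substack{c,c'\in C_T\\ c\ne c'}}\frac{\delta(T,c)}{|C_T|}\big((T,c)-(T,c')\big).
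$$
There are $\Theta(N^m)$ choices of $W$ for a decoder for $(T,c,c')$. By \eqref{avoid}, at least half of these decoders lie in $H[V']$. Express each difference on the right by averaging \eqref{decode} over them, and add the resulting coefficients to the weights, for all $T$.

An edge $e(U,c)$ is affected by $O(N^m)$ decoders, since there are $O(N^{m-1})$ choices of $W\ge U$, then $O(1)$ choices of $T$ and $O(N)$ of the other color. Each of them changes its weight by $O(\theta N^{-m})$. So all weights are still $1+O(\theta)$, and all weighted degrees are now $\omega+O(N^{2/3})$. Keep each edge independently with probability half its weight, and apply the Chernoff bound.
\end{proof}

\begin{thm}\label{Complete}
Fix $\eta>0$ and let $n$ be large. If $J\subseteq V(H)$ is $N^{-\eta}$-bounded and $V(H)\setminus J\in\Lat$, then $V(H)\setminus J$ is matchable.
\end{thm}
\begin{proof}
Let $\rho=\rho(r,1)$ be as in Lemma \ref{Nibble}, and put $\theta=N^{-\min(\eta,\,\rho/(2r))}$. Put each vertex outside $J$ into a set $R$ independently with probability $\theta$. Note that $\mathbb E\beta_T(R)=\theta\beta_T(V(H)\setminus J)=0$. By the Chernoff bound we can fix $R$ so that it is $O(\theta)$-bounded, $|\beta_T(R)|\le N^{2/3}$ for all $T$, and every vertex lies in $\Omega(\theta^{r-1}N)$ edges whose other vertices are in $R$.

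Take $A$ from Proposition \ref{Absorber}. The case $X=\emptyset$ shows that $A\in\Lat$. Hence $V'=V(H)\setminus(J\cup R\cup A)$ satisfies $\beta_T(V')=-\beta_T(R)$. By Lemmas \ref{Boost} and \ref{Nibble}, there is a matching in $H[V']$ whose uncovered set $V''$ is $N^{-\rho}$-bounded.

Each $v\in V''$ has $\Omega(N^{1-\rho/2})$ candidate edges, namely those through $v$ with all other vertices in $R$. A vertex of $R$ lies in $O(N^{1-\rho})$ edges that meet $V''$. So each candidate meets $O(N^{1-\rho})$ candidates of other vertices. By Haxell's theorem \cite{Haxell}, if the vertices of a graph of maximum degree $d\ge1$ are partitioned into parts of size at least $2d$, then some independent set meets every part. We can thus choose pairwise disjoint candidates, one for each $v\in V''$.

The uncovered part of $V(H)\setminus J$ is now $A\cup X$ for some $X\subseteq R$. Since $V(H)\setminus J$ and $A$ lie in $\Lat$, so does $X$. Therefore $A\cup X$ is matchable.
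\end{proof}

\section{Coloring $J_q(n,m)$ when $n$ is large}\label{sec:leaves}

The leave of any color class is congruent to $\one$ modulo $\Lambda$. To apply Theorem \ref{Complete}, we need sparse sets in this congruence class that together cover each $t$-space only a few times.

\subsection{The group of obstructions}

Let $\Gamma=\Z^{\G_t}/\Lambda$, a finite group annihilated by $\Delta$. Let $p^b$ be the largest power of $p$ dividing $\Delta$. Then $\Gamma'=p^b\Gamma$ is the subgroup of elements of order prime to $p$. Put $\Gamma_0=(q+1)\Gamma'$. Since $\omega\one=\partial\one\in\Lambda$ and $p\nmid\omega$, the class of $\one$ lies in $\Gamma'$.

We use Chandler's diagonal form for the inclusion matrices of subspaces \cite{Chandler}; see also \cite[Section 3.4]{Sin}. Let $\mu_0=1$ and $\mu_i=\binom ni_q-\binom n{i-1}_q$. For $n\ge2j-1$, the cokernel of $\partial:\Z^{\G_j}\to\Z^{\G_{j-1}}$ is finite, and its part of order prime to $p$ is isomorphic to
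\begin{equation}\label{snf}
\bigoplus_{i=0}^{j-1}\big(\Z/[j-i]\Z\big)^{\mu_i}.
\end{equation}

\begin{lem}\label{Group}
\begin{enumerate}
\item If $\gcd(a,m!)=1$, then $\one\in\Lambda$.
\item If the class of $x\in\Z^{\G_t}$ lies in $\Gamma'$ and $\partial x\equiv0\pmod{q+1}$, then this class lies in $\Gamma_0$.
\item There are sets $Q_c\subseteq\G_t$, for $c\in C$, such that $\sum_cQ_c$ is $\theta$-bounded and, for each $c$, every element of $\Gamma_0$ is represented by a vector supported on $Q_c$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Here $\omega$ is coprime to $p,[1],\dots,[m]$, and so to $|\Gamma|$. It annihilates the class of $\one$.

(2) The number $[i]$ is $0$ or $1$ modulo $q+1$ according as $i$ is even or odd. By \eqref{snf}, the image of $\partial$ on $(\Z/(q+1)\Z)^{\G_j}$ has order $(q+1)^{\mu_{j-1}+\mu_{j-3}+\cdots}$. The product of these orders for $j=m$ and $j=t$ is $(q+1)^{|\G_t|}$. Moreover $\partial\partial\equiv0\pmod{q+1}$. Thus image and kernel coincide in $(\Z/(q+1)\Z)^{\G_t}$, and the class of $x$ lies in $(q+1)\Gamma\cap\Gamma'=\Gamma_0$.

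(3) Take $j=m$ in \eqref{snf}. Multiplication by $q+1$ annihilates the summands with $i\ge t-1$. So $\Gamma_0$ is trivial if $t=1$, and otherwise $\log_2|\Gamma_0|=O(N^{t-2})$. It is generated by the classes $\gamma_T$ of the vectors $(q+1)p^bT$. By Lemma \ref{Sample} and the transitivity of $\GL_n(q)$ on $\G_t$, any fixed $\gamma_T$ lies in the span of $\lceil2\log_2|\Gamma_0|\rceil$ random generators with probability at least $1/2$. Let $Q_c$ be the union of $n^2$ independent samples of this size. With high probability, the $\gamma_T$ with $T\in Q_c$ generate $\Gamma_0$ for every $c$. In all we sample $\tO(N^{t-1})$ spaces, and each contains a given $(t-1)$-space with probability $O(N^{1-t})$. So with high probability each $(t-1)$-space lies in $\tO(1)$ of them.
\end{proof}

\subsection{Leaves when $n-m+1$ is even}

If $a$ is even, the proof of Proposition \ref{Low2} shows that each leave has at least $q^2$ members through every $(t-1)$-space. We attain this almost everywhere by using copies of the following family.

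\begin{lem}\label{Gadget}
There is a nonempty set $\mathcal P\subseteq\G_t$, contained in a subspace of bounded dimension, such that every $(t-1)$-space lies in $0$ or $q^2$ members of $\mathcal P$, and the class of $\mathcal P$ lies in $\Gamma'$.
\end{lem}
\begin{proof}
Apply $(*)$ with $j=t$ and $s=\max(t,b)$. Let $\mathcal C$ be the set of graphs of the maps $\varphi$ with $\sigma(\varphi)=0$. These are $t$-spaces in $V_0=\F_q^t\oplus L$. Each $(t-1)$-space lies in at most one of them. If $t\ge2$, each $(t-2)$-space lies in $0$ or $q^s$ of them, as one sees by first extending a linear map to a fixed hyperplane. Embed $V_0\oplus B$ in $\F_q^n$, where $\dim B=2$. For $Q\in\mathcal C$ put $W_Q=Q\oplus B$ and
$$\mathcal P_Q=\{T\in\G_t:T\le W_Q,\ T\cap B=0\}.$$
Let $\mathcal P$ be the union of the sets $\mathcal P_Q$. They are disjoint, since $T+B=W_Q$ for $T\in\mathcal P_Q$.

Suppose that a $(t-1)$-space $S$ lies in a member of $\mathcal P_Q$. Its projection to $V_0$ is a $(t-1)$-space, and so it determines $Q$. The members of $\mathcal P$ through $S$ correspond to the points of the projective plane $W_Q/S$ outside the line $(S+B)/S$. There are $q^2$ of these.

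Let $I_Q$ be the set of all $t$-spaces of $W_Q$, and $D_Q$ the set of those containing $B$. A member $T$ of $I_Q$ lies in $0$, $1$ or $q+1$ of the $m$-spaces $U$ with $B\le U\le W_Q$, according as $\dim(T\cap B)$ is $0$, $1$ or $2$. Hence
$$\mathcal P_Q=I_Q-\sum_{B\le U\le W_Q}\partial U+qD_Q,\qquad(q+1)I_Q=\sum_{U\le W_Q}\partial U.$$
The second identity puts the class of $I_Q$ in $\Gamma'$. The vector $\sum_QD_Q$ is zero if $t=1$, and otherwise has entries $0$ and $q^s$. So it is divisible by $p^b$, and its class lies in $\Gamma'$ too. Summing the first identity over $Q$ completes the proof.
\end{proof}

Put $g=0$ if $a$ is odd and $g=q$ if $a$ is even. From now on we take $k=\omega+g$.

\begin{prop}\label{Leaves}
For some $\theta$, there are $\theta$-bounded sets $L_c\subseteq\G_t$ and vectors $\kappa_c\in\Z^{\G_t}$, for $c\in C$, such that
$$\sum_cL_c=g\one,\qquad L_c+\kappa_c\equiv\one\pmod\Lambda,\qquad\sum_c\supp\kappa_c\text{ is $\theta$-bounded}.$$
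\end{prop}
\begin{proof}
\textbf{Case 1}: $a$ is odd. Every entry of $\partial\one\in\Z^{\G_{t-1}}$ equals $[a+1]$, which is divisible by $q+1$. By Lemma \ref{Group}, $\one$ is congruent to a vector $\kappa_c$ supported on $Q_c$. Take $L_c=\emptyset$.

\medskip\noindent\textbf{Case 2}: $a$ is even. Split $C$ into sets $C_1,\dots,C_q$ of size $\omega/q+O(1)$. For an image $\mathcal P'$ of $\mathcal P$ under $\GL_n(q)$, let $\operatorname{sh}\mathcal P'$ be the set of $(t-1)$-spaces that it covers. For each $i$, form a hypergraph on $\G_t\cup(\G_{t-1}\times C_i)\subseteq V(H_t)$ with edges
$$\mathcal P'\cup(\operatorname{sh}\mathcal P'\times\{c\}),\qquad c\in C_i.$$
Degrees are constant on each of the two types of vertices. We have $[t]\,|\mathcal P|=q^2|\operatorname{sh}\mathcal P|$ and $[t]\,|\G_t|=(q\omega+1)|\G_{t-1}|$, and therefore
$$\frac{\deg T}{\deg(S,c)}=\frac{q^2|C_i|}{q\omega+1}=1+O(1/N).$$
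For distinct vertices $u,v$, the orbit of $v$ under the stabilizer of $u$ in $\GL_n(q)\times\Sym(C_i)$ has size $\Omega(N)$. So, if $D$ is the maximum degree, all codegrees are $O(D/N)$. In particular $D=\Omega(N)$, and clearly $D\le N^{O(1)}$.

Take a matching from Lemma \ref{Nibble} for each $i$. Let $P_c$ be the union of the sets $\mathcal P'$ used with color $c$, and let $Z_i$ be the set of $t$-spaces missed by the $i$-th matching. Then
\begin{equation}\label{part}
Z_i+\sum_{c\in C_i}P_c=\one.
\end{equation}
Moreover $\partial P_c(S)$ is $q^2$ if $(S,c)$ is covered and $0$ otherwise. The union $R$ of the $q$ uncovered sets is $\theta$-bounded for some $\theta$.

Consider the following combination of edges of $H_t$:
$$x=\sum_{c\in C}\sum_{T\in\G_t}\big(1-P_c(T)\big)e(T,c).$$
Its entry at $T$ is $\omega+\sum_iZ_i(T)$, and its entry at $(S,c)$ is $[a+1]-\partial P_c(S)$. Modulo $q+1$ we have $\omega\equiv0$ and $[a+1]\equiv q^2\equiv1$. So $x\equiv x'\pmod{q+1}$ for a vector $x'$ supported on $R$. Apply Proposition \ref{Gen} to $R$ in $H_t$. We obtain
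$$x\equiv x'=\pi(x')\equiv\pi(x)=\sum_{e(T,c)\in\Q}\lambda_{T,c}\,e(T,c)\pmod{q+1}.$$
Replace each $\lambda_{T,c}$ by a multiple of $p^b$ congruent to it modulo $q+1$, and put $\kappa'_c=\sum_T\lambda_{T,c}T$. The entries at the vertices $(S,c)$ give
$$\partial(\one-P_c-\kappa'_c)\equiv0\pmod{q+1}.$$
The classes of $\one$, $P_c$ and $\kappa'_c$ all lie in $\Gamma'$. By Lemma \ref{Group}, $\one-P_c-\kappa'_c$ is congruent modulo $\Lambda$ to a vector $\kappa''_c$ supported on $Q_c$.

Pick a color $c_i$ in each $C_i$. For $c=c_i$ put $L_c=P_c+Z_i$ and $\kappa_c=\kappa'_c+\kappa''_c-Z_i$. For the other colors put $L_c=P_c$ and $\kappa_c=\kappa'_c+\kappa''_c$. The congruences hold by construction, and $\sum L_c=q\one$ by \eqref{part}. For a fixed $S$, the number of pairs $(T,c)$ with $S<T\in\supp\kappa'_c$ is at most $\sum_c\deg_\Q(S,c)$. This is $\tO(\theta N)$ because $\Q$ is $\theta$-sparse. So all the boundedness conditions hold once $\theta$ is multiplied by a fixed power of $n$.
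\end{proof}

\subsection{The coloring}

\begin{proof}[Proof of Theorem \ref{Main}]
The lower bounds are the clique bound and Propositions \ref{Low1} and \ref{Low2}.

Suppose first that $\gcd(a,m!)=1$, so that $k=\omega$. By Lemmas \ref{Group}(1) and \ref{Lattice} we have $V(H)\in\Lat$. Theorem \ref{Complete} with $J=\emptyset$ gives a coloring with $\omega$ colors.

In the other cases we must find a coloring with $k+1$ colors. Take $L_c$ and $\kappa_c$ from Proposition \ref{Leaves}. As $\Delta\Z^{\G_t}\subseteq\Lambda$, we may assume that the entries of $\kappa_c$ lie in $\{-\Delta+1,\dots,0\}$. Write $\kappa_c$ as a sum of terms $-T$, and replace each term by the congruent set $\partial U-T$, where $U$ is an $m$-space containing $T$. Choosing $U$ is a task in $H_t$ with base and root $T$, and we give it the forbidden set $L_c$. Lemma \ref{Embed} produces pairwise disjoint sets $K_c\subseteq\G_t$ with $K_c\cap L_c=\emptyset$ and $K_c\equiv\kappa_c\pmod\Lambda$. Their union $E$ is $O(\theta)$-bounded, and
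$$E\equiv k\one-g\one=\omega\one\equiv0\pmod\Lambda.$$

Fix a color $c_0$. By Lemma \ref{Embed} again, choose an $m$-space $U_T>T$ for each $T\in E$, so that the sets $\partial U_T-T$ are pairwise disjoint, avoid $E\cup L_{c_0}$, and have an $O(\theta)$-bounded union $E'$. No two members of $M=\{U_T:T\in E\}$ share a $t$-space, so $M$ is an independent set of $J_q(n,m)$. Also $\partial M=E+E'$, and hence $E'\in\Lambda$.

Put $J_{c_0}=L_{c_0}\cup K_{c_0}\cup E'$, and $J_c=L_c\cup K_c$ for $c\ne c_0$. These are disjoint unions, so $\one-J_c\in\Lambda$ for all $c$, and
$$\sum_c(\one-J_c)=\omega\one-\partial M=\partial(\one-M).$$
Let $J=M\cup\{(T,c):T\in J_c\}$. By Lemma \ref{Lattice}, $V(H)\setminus J\in\Lat$. A $t$-space lies in at most $q+2$ vertices of $J$, and a flat $(S,c)$ with $S\in\G_{t-1}$ lies in $O(\theta N)$ of them. So $J$ is $O(\theta)$-bounded.

By Theorem \ref{Complete}, $V(H)\setminus J$ has a perfect matching. This is a proper coloring of $\G_m\setminus M$ with $k$ colors. Giving $M$ one further color, we obtain $\chi(J_q(n,m))\le\omega+g+1$, as required.
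\end{proof}

\section{Concluding Remarks}

Theorem \ref{Main} does not hold for all $n\ge2m$. The graph $J_2(6,3)$ has $1395$ vertices and independence number $77$ \cite{HKK}. It therefore needs at least $19$ colors, while the formula gives $18$. We have not estimated $n_0(q,m)$, and our proof says nothing about small dimensions. These contain hard problems: for $(n,m)=(7,3)$ the formula would give a large set of $q$-analogues of the Fano plane.

It would be interesting to know whether $n_0$ can be chosen independently of $q$. The edges of $H$ have $[m]+1$ vertices, so the error term in Lemma \ref{Nibble} deteriorates as $q$ grows, and a more algebraic construction seems to be needed.

\end{document}
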